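\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Open problem}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\dep}{\operatorname{depth}}

\begin{document}

\title[Ramanujan congruences in every rank]
{Ramanujan-style congruences for prime level in every rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

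\begin{abstract}
We study congruences modulo a prime $\ell$ between the trivial representation of $\GL_n$ over an imaginary quadratic field and conjugate self-dual cusp forms that are Steinberg at a split prime $p$. For $4\nmid n$ and $\ell$ outside an explicit finite set, such a congruence exists if and only if the order of $p$ modulo $\ell$ is less than $n$. This extends Mazur's criterion to higher rank and gives a converse to a construction of Martin-Wakatsuki. We also treat squarefree levels, moduli dividing Bernoulli numbers and arbitrary square-integrable components, and we obtain necessary conditions in general weight. As an application we bound from below the degree of the coefficient field.
\end{abstract}

\maketitle

\section{Introduction}
Ramanujan observed in 1916 that
$$\tau(m)\equiv\sigma_{11}(m)\pmod{691}$$
for all $m\ge1$. The modulus is the numerator of $B_{12}/24$, which is, up to sign, the constant term of the Eisenstein series of weight $12$. At a prime level $p$ new moduli appear, coming from an Euler factor at $p$. They were found in weight $2$ by Mazur \cite{maz}, and in higher weight by Billerey-Menares \cite{bime}, Dummigan-Fretwell \cite{dufr} and Gaba-Popa \cite{gapo}. Kumar, Kumari, Moree and Singh \cite{kkms} proved a criterion that includes the Atkin-Lehner sign. In weight $2$ the answer is as follows.

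\begin{thm}[Mazur \cite{maz}]\label{mazur}
Let $p$ and $\ell\ge5$ be distinct primes. There is a newform $f$ of weight $2$ for $\Gamma_0(p)$ with $a_f(q)\equiv1+q$ modulo a prime above $\ell$, for all primes $q\ne p$, if and only if $\ell\mid p-1$.
\end{thm}

The numbers $1+q$ are the Hecke eigenvalues of the trivial representation of $\GL_2$, so the same question can be asked in any rank. Martin \cite{mar} constructed the congruence of Theorem \ref{mazur} from Eichler's mass formula. Martin-Wakatsuki \cite{mawa} extended this construction to higher rank. For unitary groups of prime rank they obtained congruences with cusp forms that are not lifts from smaller groups, by working with division algebras and the endoscopic classification. Their conditions are sufficient ones. Our aim is a necessary and sufficient condition, with no primality assumption on the rank.

To state it, fix an imaginary quadratic field $K$ of discriminant $-D$, class number $h$ and quadratic character $\epsilon$. Let $n\ge2$, and let $N>1$ be a squarefree product of primes that split in $K$. A \emph{form of rank $n$ and level $N$} is a cuspidal automorphic representation $\Pi$ of $\GL_n(\A_K)$ such that
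\begin{itemize}
\item $\Pi^\vee\cong\Pi^c$, where $c$ is complex conjugation;
\item $\Pi_\infty$ has the infinitesimal character of the trivial representation;
\item $\Pi$ is unramified at the primes not dividing $ND$;
\item $\Pi_\fp$ is the Steinberg representation $\St_n$ for every $\fp\mid N$.
\end{itemize}
If $\fq\nmid ND$ has prime norm $q$, let $a_{\fq,i}(\Pi)$, $1\le i\le n$, be the eigenvalues of the standard Hecke operators at $\fq$. For the trivial representation these are the Gaussian binomial coefficients $\binom ni_q$.

Given a prime $\ell$, fix an isomorphism $\mathbb C\cong\overline\Q_\ell$, and let $v$ be the valuation with $v(\ell)=1$. Put
$$\dep(\Pi)=\inf_{\fq\nmid\ell ND,\ 1\le i\le n}v\left(a_{\fq,i}(\Pi)-\binom ni_q\right),$$
where $\fq$ runs over primes of degree one. We call $\Pi$ \emph{Eisenstein modulo $\ell$} if its depth is positive. The role of the constant term is played by
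$$\mathcal N_n(N)=\mathcal B_n\prod_{p\mid N}\prod_{j=1}^{n-1}(p^j-1),\qquad
\mathcal B_n=\prod_{j=2}^n\frac{B_{j,\epsilon^j}}{j}.$$
Here $B_{j,\epsilon^j}$ is $B_j$ for even $j$ and the generalized Bernoulli number $B_{j,\epsilon}$ for odd $j$.

\subsection{The criterion}
For $\ell\nmid2D$ let $A$ be the $\ell$-part of the class group of $K(\zeta_\ell)$, let $A(\psi)$ be its eigenspace for a character $\psi$ of $\mathrm{Gal}(K(\zeta_\ell)/\Q)$, and let $\omega$ be the Teichm\"uller character. Call a prime $\ell>n+1$ with $\ell\nmid D$ \emph{admissible} if
\begin{itemize}
\item[(A1)] $\ell\nmid q^j-1$ for all primes $q\mid D$ and $2\le j\le n$;
\item[(A2)] $A(\omega^{-j}\epsilon^j)=0$ for $1\le j\le n-1$.
\end{itemize}
The characters in (A2) are even, so (A2) holds if $\ell$ does not divide the class number of $K(\zeta_\ell)^+$. For given $K$ and $n$, all but finitely many primes are admissible (Lemma \ref{classgroup}).

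\begin{thm}\label{main}
If $n$ is even, suppose that the number of prime factors of $N$ is congruent to $n/2$ modulo $2$. Let $\ell>n+1$ be an admissible prime not dividing $NDh$. Then the following are equivalent:
\begin{itemize}
\item[$(1)$] $\ell\mid\mathcal N_n(N)$;
\item[$(2)$] some form of rank $n$ and level $N$ is Eisenstein modulo $\ell$.
\end{itemize}
The implication $(2)\Rightarrow(1)$ does not need the parity condition. The implication $(1)\Rightarrow(2)$ does not need admissibility, and it holds in the stronger form
\begin{equation}\label{depth}
\sum_\Pi\dep(\Pi)\ge v\bigl(\mathcal N_n(N)\bigr),
\end{equation}
where $\Pi$ runs over the Eisenstein forms of rank $n$ and level $N$.
\end{thm}

Let $\Sigma(K,n)$ be the finite set consisting of the primes $\ell\le n+1$, the inadmissible primes, and the primes dividing $Dh$ or the numerator of $\mathcal B_n$.

\begin{cor}\label{primelevel}
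Suppose that $4\nmid n$ and $\ell\notin\Sigma(K,n)$. Let $p\ne\ell$ split in $K$. There is a form of rank $n$ and level $p$ that is Eisenstein modulo $\ell$ if and only if the order of $p$ modulo $\ell$ is less than $n$.
\end{cor}

If $p$ has order exactly $n$, a congruence appears once we allow a different local component.

\begin{thm}\label{discrete}
Let $n$, $\ell$ and $p$ be as in Corollary \ref{primelevel}, and let $e$ be the order of $p$ modulo $\ell$. In the definition of a form of level $p$, allow $\Pi_\fp$ to be any square-integrable representation for $\fp\mid p$. Then an Eisenstein form exists if and only if $e\le n$. If $e=n$, it can be taken supercuspidal at the primes above $p$.
\end{thm}

For $n=2$ this corresponds to the congruences of level $p^2$ with $p\equiv-1\pmod\ell$ studied by Lang-Wake \cite{lawa}.

\subsection{Other weights}
The necessity in both theorems is a case of the next result. We write $\rho_\Pi$ for the $\ell$-adic representation attached to $\Pi$ (see Section \ref{galois}) and $\chi$ for the mod $\ell$ cyclotomic character.

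\begin{thm}\label{necessary}
Let $\Pi$ be a regular algebraic, conjugate self-dual cuspidal representation of $\GL_n(\A_K)$, unramified outside $ND$. Suppose that, for $\fp\mid N$, the component $\Pi_\fp$ is the twist of $\St_n$ by the unramified character taking the value $\alpha_\fp$ on a uniformizer. Let $\ell\nmid2ND$, and let $k_1<\dots<k_n\le k_1+\ell-2$ be integers. Suppose that the Hodge-Tate weights of $\rho_\Pi$ lie in $[k_1,k_n]$ and that
$$\overline\rho_\Pi^{\,\rm ss}\cong\chi^{k_1}\oplus\dots\oplus\chi^{k_n}.$$
Then for every $t$ with $1\le t<n$, at least one of the following holds:
\begin{itemize}
\item[(a)] $v(\alpha_\fp p^m-p^{k_i})>0$ for some $\fp\mid p\mid N$ and some $i\le t\le m\le n-1$;
\item[(b)] $\ell\mid q^{k_j-k_i+1}-1$ for some prime $q\mid D$ and some $i\le t<j$;
\item[(c)] $A(\omega^{k_i-k_j})\oplus A(\omega^{k_i-k_j}\epsilon)\ne0$ for some $i\le t<j$.
\end{itemize}
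\end{thm}

A classical newform of weight $k$, level $p$ and Atkin-Lehner sign $\varepsilon$ corresponds to $n=2$, $k_1=1-k/2$, $k_2=k/2$ and $\alpha_\fp=-\varepsilon$. In that case (a) is the condition $\ell\mid\varepsilon+p^{k/2}$ of \cite{kkms}.

We should be clear about the limits of these results. Existence is proved only in the trivial weight, and at prime level only for $4\nmid n$. We do not determine the exact index of the Eisenstein ideal, and we obtain nothing new for $\GL_2$ over $\Q$. The methods are also not new. The existence argument is that of \cite{mar,mawa}, with the base change of Clozel-Labesse in place of the endoscopic classification, which is what allows composite $n$. The necessity argument is a form of Ribet's method \cite{rib}, as developed in higher rank by Bella\"iche-Chenevier \cite{bech}. What is new, to our knowledge, is that the two conditions coincide.

\subsection{Plan of the article}
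Section \ref{pre} collects the results that we quote. In Section \ref{proofmain} we prove Theorem \ref{main}, assuming Theorem \ref{necessary}. The latter is proved in Section \ref{variants}, together with Theorem \ref{discrete}. Section \ref{examples} contains examples, and Section \ref{degree} the application to coefficient fields.

\section{Required preliminaries}\label{pre}

\subsection{Notation}
The letters $p$, $q$ and $\ell$ denote rational primes. For a rational number $x$, the relation $\ell\mid x$ means $v(x)>0$. Frobenius elements are arithmetic, and the cyclotomic character has Hodge-Tate weight $1$. For $\ell>n+1$ with $\ell\nmid D$, each factor of $\mathcal B_n$ is $\ell$-integral.

\subsection{Galois representations}\label{galois}
Let $\Pi$ be a regular algebraic, conjugate self-dual cuspidal representation of $\GL_n(\A_K)$ that is square-integrable at some finite place. By Harris-Taylor \cite[Theorem VII.1.9]{hata} and Taylor-Yoshida \cite{tayo}, there is a continuous irreducible representation
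$$\rho_\Pi:\mathrm{Gal}(\overline K/K)\to\GL_n(\overline\Q_\ell)$$
compatible with the local Langlands correspondence at all places not above $\ell$. We use the dual of their representation. It has the following properties.
\begin{itemize}
\item[(G1)] Let $\fq\nmid\ell$ be a prime at which $\Pi$ is unramified. Then $\rho_\Pi$ is unramified at $\fq$. If $\fq$ has prime norm $q$, the characteristic polynomial of Frobenius is
$$X^n+\sum_{i=1}^n(-1)^iq^{i(i-1)/2}a_{\fq,i}(\Pi)X^{n-i},$$
and its roots have complex absolute value $q^{(n-1)/2}$.
\item[(G2)] If $\Pi_\fp$ is as in Theorem \ref{necessary} and $\fp\nmid\ell$, the decomposition group at $\fp$ preserves a full flag $0=V_0\subset V_1\subset\dots\subset V_n$. It acts on $V_m/V_{m-1}$ by the unramified character sending Frobenius to $\alpha_\fp p^{n-m}$.
\item[(G3)] If $\Pi$ is unramified above $\ell$, then $\rho_\Pi$ is crystalline above $\ell$. If $\Pi_\infty$ has the infinitesimal character of the trivial representation, the Hodge-Tate weights are $0,1,\dots,n-1$.
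\end{itemize}
For $a_{\fq,i}=\binom ni_q$ the polynomial in (G1) is $\prod_{i=0}^{n-1}(X-q^i)$. By the theorems of Chebotarev and Brauer-Nesbitt, an Eisenstein form therefore satisfies
\begin{equation}\label{eis}
\overline\rho_\Pi^{\,\rm ss}\cong1\oplus\chi\oplus\dots\oplus\chi^{n-1}.
\end{equation}
By (G1) and the inequality of the means,
\begin{equation}\label{ram}
|a_{\fq,1}(\Pi)|\le nq^{(n-1)/2}<1+q+\dots+q^{n-1}.
\end{equation}
In particular, every form has finite depth.

\subsection{Definite unitary groups}\label{unitary}
Assume the parity condition of Theorem \ref{main}. By \cite[\S3.3]{cht} there is a central division algebra $B$ of degree $n$ over $K$, split outside $N$ and a division algebra at each prime above $N$, with an involution of the second kind whose unitary group $G/\Q$ has the following properties. The group $G(\mathbb R)$ is compact, and $G$ is quasi-split at every prime not dividing $N$. For $p\mid N$ we choose $\fp\mid p$ and identify $G(\Q_p)$ with $B_\fp^\times$. For a split prime $q\nmid N$, each $\fq\mid q$ gives an isomorphism $G(\Q_q)\cong\GL_n(K_\fq)$. The centre $Z$ of $G$ is the norm one torus of $K$, and the reduced norm maps $G$ onto the same torus.

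Let $U=\prod U_q\subset G(\A_f)$, where $U_q$ is hyperspecial for $q\nmid ND$, is the special parahoric subgroup used in \cite{ghy} for $q\mid D$, and is the unit group of the maximal order of $B_\fp$ for $q=p\mid N$. Put
$$X=G(\Q)\backslash G(\A_f)/U,\qquad\Gamma_x=G(\Q)\cap xUx^{-1},\qquad\mu=\sum_{x\in X}\frac1{|\Gamma_x|}.$$
The set $X$ and the groups $\Gamma_x$ are finite. The mass formula of Gan-Hanke-Yu \cite[Proposition 2.13]{ghy} states that, up to sign and a power of $2$,
\begin{equation}\label{mass}
\mu=\prod_{j=1}^nL(1-j,\epsilon^j)\ \prod_{p\mid N}\frac{\prod_{j=1}^n(p^j-1)}{p^n-1}.
\end{equation}
The factor at $p$ compares the reductive quotients $\GL_n(\F_p)$ and $\F_{p^n}^\times$ of the two parahoric subgroups.

\begin{lem}\label{primeto}
Let $\ell>n+1$ and $\ell\nmid NDh$. Then $v(\mu)=v(\mathcal N_n(N))$. The groups $\Gamma_x$ and $C=Z(\Q)\backslash Z(\A_f)/(Z(\A_f)\cap U)$ have order prime to $\ell$.
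\end{lem}

\begin{proof}
We have $\ell\ge5$, so $L(0,\epsilon)=2h/|\OO_K^\times|$ is an $\ell$-adic unit. For $j\ge2$ we have $L(1-j,\epsilon^j)=-B_{j,\epsilon^j}/j$. The first claim now follows from \eqref{mass}.

An element of order $\ell$ in $B^\times$ would generate over $K$ a subfield isomorphic to $K(\zeta_\ell)$. This field has degree $\ell-1>n$, which is impossible.

By Hilbert's Theorem 90, $y\mapsto y/\overline y$ maps the finite ideles of $K$ onto $Z(\A_f)$. The quotient of $Z(\Q)\backslash Z(\A_f)$ by the maximal compact subgroup is therefore a quotient of the class group of $K$. The group $Z(\A_f)\cap U$ agrees with that maximal compact subgroup outside $D$. For $q\mid D$, the group $Z(\Q_q)$ has a pro-$q$ subgroup of index at most $2$, so its finite quotients have order prime to $\ell$.
\end{proof}

The next statement combines the base change of Clozel-Labesse \cite[Th\'eor\`eme A.5.2]{clla} with the global Jacquet-Langlands correspondence \cite[Theorem VI.1.1]{hata}. See the proof of \cite[Proposition 3.3.4]{cht}, where they are applied to the same group.

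\begin{prop}\label{bc}
Let $\pi$ be an automorphic representation of $G(\A)$ with $\pi_\infty$ trivial and $\pi_q^{U_q}\ne0$ for $q\nmid ND$. There is a conjugate self-dual representation $\Pi$ in the discrete spectrum of $\GL_n(\A_K)$ with the following properties.
\begin{itemize}
\item[$(1)$] $\Pi_\infty$ has the infinitesimal character of the trivial representation, and $\Pi$ is unramified outside $ND$.
\item[$(2)$] $\Pi_\fq\cong\pi_q$ for $\fq$ above a split prime $q\nmid N$.
\item[$(3)$] For $p\mid N$, the component $\Pi_\fp$ is either the square-integrable Jacquet-Langlands transfer of $\pi_p$ or the Speh representation with the same cuspidal support.
\end{itemize}
\end{prop}

So if $\pi_p$ is trivial, then $\Pi_\fp$ is $\St_n$ or trivial. If the transfer of $\pi_p$ is supercuspidal, then $\Pi_\fp$ is that transfer. By M\oe glin-Waldspurger \cite{mowa}, a discrete representation with a tempered local component is cuspidal.

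\subsection{Class groups}
Let $\ell\nmid2D$. The degree of $K(\zeta_\ell)/K$ is prime to $\ell$. By inflation-restriction and class field theory, $H^1(K,\F_\ell(m))$ contains a non-zero class that is unramified everywhere if and only if $A(\omega^m)\oplus A(\omega^m\epsilon)\ne0$.

\begin{lem}\label{classgroup}
Let $\ell>n+1$, $\ell\nmid D$ and $1\le j\le n-1$.
\begin{itemize}
\item[$(1)$] If $A(\omega^{-j}\epsilon^{j+1})\ne0$, then $\ell\mid B_{j+1,\epsilon^{j+1}}/(j+1)$.
\item[$(2)$] If $A(\omega^{-j})\oplus A(\omega^{-j}\epsilon)\ne0$, then $\ell$ divides the order of the finite group $K_{2j}(\OO_K)$.
\end{itemize}
In particular, all but finitely many primes are admissible.
\end{lem}

\begin{proof}
(1) The character $\psi=\omega^{-j}\epsilon^{j+1}$ is odd, and $\psi\ne\omega$ because $j+1<\ell-1$. The order of $A(\psi)$ is then the $\ell$-part of $B_{1,\psi^{-1}}$ by \cite[Theorem 2]{mawi}. The Kummer congruences give $B_{1,\psi^{-1}}\equiv B_{j+1,\epsilon^{j+1}}/(j+1)\pmod\ell$.

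(2) An everywhere unramified class in $H^1(K,\F_\ell(-j))$ is locally trivial above $\ell$, since inertia there has no invariants on $\F_\ell(-j)$. If such a class is non-zero, Poitou-Tate duality gives $H^2(\OO_K[1/\ell],\F_\ell(j+1))\ne0$. This group is a quotient of $K_{2j}(\OO_K)$ by Soul\'e and Dwyer-Friedlander, and $K_{2j}(\OO_K)$ is finite by Quillen and Borel; see \cite[Chapter VI]{wei}.
\end{proof}

\subsection{A splitting lemma at $\ell$}

\begin{lem}\label{fl}
Let $L/\Q_\ell$ be finite and unramified. Let $\Lambda$ be a stable lattice in a crystalline representation of $\mathrm{Gal}(\overline L/L)$ with Hodge-Tate weights in $[a,a+\ell-2]$. Suppose that the reduction of $\Lambda$ has a subquotient
$$0\to\chi^s\to W\to\chi^{s'}\to0,\qquad a\le s<s'\le a+\ell-2.$$
Then $W$ is split.
\end{lem}

\begin{proof}
After a twist we may assume that $a=2-\ell$. We use the covariant Fontaine-Laffaille functor \cite{fola} on modules with filtration in degrees $0,\dots,\ell-2$. It is exact and fully faithful. Its essential image is stable under subquotients and contains the reduction of $\Lambda$. The character $\chi^{-m}$ comes from a module whose only filtration jump is in degree $m$.

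So $W$ comes from a module $M$, killed by $\ell$, with a submodule $M'$ having its jump at $-s$ and with quotient $M''$ having its jump at $m=-s'<-s$. Then $\Fil^mM=M$ and $\Fil^{m+1}M=M'$. The divided Frobenius $\varphi_m$ vanishes on $\Fil^{m+1}M$, so its image $M_0$ has length at most that of $M''$. As $M_0$ maps onto $M''$, it is a complement to $M'$. It is stable under $\varphi_m$ and meets $\Fil^{m+1}M$ trivially. Hence it is a subobject, and it splits the extension.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofmain}

We first prove \eqref{depth}, which shows that $(1)$ implies $(2)$. Put $r=v(\mathcal N_n(N))$.

Let $\mathcal A$ be the module of functions $X\to\Z_\ell$. By Lemma \ref{primeto} we may define
$$\langle\phi,\phi'\rangle=\sum_{x\in X}\frac{\phi(x)\phi'(x)}{|\Gamma_x|}\in\Z_\ell,\qquad
\mathcal A^0=\{\phi\in\mathcal A:\langle\phi,1\rangle=0\}.$$
Let $\mathcal T$ be the following commuting family of operators on $\mathcal A$:
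\begin{itemize}
\item the Hecke operators $T_{\fq,i}$, for $\fq\nmid\ell ND$ of degree one;
\item translation by the elements of $Z(\A_f)$;
\item translation $W_p$ by a uniformizer of $B_\fp$, for $p\mid N$.
\end{itemize}
Each $T\in\mathcal T$ multiplies the constant function by an integer $\deg T$. This integer is $\binom ni_q$ for $T_{\fq,i}$ and $1$ for the translations. The adjoint of each $T$ is a product of members of $\mathcal T$. Hence $\mathcal T$ preserves $\mathcal A^0$ and is simultaneously diagonalizable over $\overline\Q_\ell\cong\mathbb C$.

Let $\theta_1,\dots,\theta_s$ be the distinct systems of eigenvalues on $\mathcal A^0\otimes\overline\Q_\ell$. For each $i$ choose $T_i\in\mathcal T$ for which
$$m_i=v\bigl(\theta_i(T_i)-\deg T_i\bigr)\in[0,\infty]$$
is as small as possible. The operator $\prod_i(T_i-\theta_i(T_i))$ has integral coefficients and kills $\mathcal A^0$. Fix $x\in X$, with characteristic function $\delta_x$, and put
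$$\phi=1-\mu\,|\Gamma_x|\,\delta_x.$$
Then $\phi\in\mathcal A^0$, and $\phi\equiv1\pmod{\ell^r}$ by Lemma \ref{primeto}. Applying the above operator to $\phi$ gives $\prod_i(\deg T_i-\theta_i(T_i))\equiv0\pmod{\ell^r}$. Therefore
\begin{equation}\label{sum}
m_1+\dots+m_s\ge r.
\end{equation}
The same argument is used in \cite{bkk}.

Fix $i$ with $m_i>0$. Choose an irreducible automorphic representation $\pi$ of $G(\A)$, trivial at infinity, that contributes to the $\theta_i$-eigenspace of $\mathcal A^0\otimes\mathbb C$. It is not the trivial representation. Its central character factors through $C$ and is congruent to $1$. Since $\ell\nmid|C|$, it is trivial.

For $p\mid N$, the group $U_p$ is normal in $B_\fp^\times$ with cyclic quotient, so $\pi_p$ is an unramified character. The operator $W_p^n$ acts as a central element. Thus $\theta_i(W_p)$ is an $n$-th root of unity congruent to $1$, and it equals $1$ because $\ell>n$. Hence $\pi_p$ is trivial.

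Let $\Pi$ be given by Proposition \ref{bc}. There are two cases.

\medskip\noindent
\textbf{Case (i).} \emph{$\Pi_\fp$ is trivial for some $p\mid N$.} We show that this cannot happen. By strong approximation for $\mathrm{SL}_n$, the representation $\Pi$ is one-dimensional. Then $\pi_q$ is one-dimensional at each split prime $q\nmid N$. By strong approximation for the derived group of $G$, it follows that $\pi$ is the composite of the reduced norm with a character $\psi$ of $Z(\Q)\backslash Z(\A)$. Its central character is $\psi^n$, so $\psi^n=1$.

The character $\widetilde\psi(y)=\psi(y/\overline y)$ is a Hecke character of $K$ of order dividing $n$, unramified above $\ell$, and
$$\theta_i(T_{\fq,1})=\widetilde\psi(\fq)\,(1+q+\dots+q^{n-1}).$$
If $q\equiv1\pmod\ell$, the last factor is congruent to $n$. For such $\fq$ we get $\widetilde\psi(\fq)\equiv1$, and so $\widetilde\psi(\fq)=1$. By Chebotarev's theorem, the field cut out by $\widetilde\psi$ lies in $K(\zeta_\ell)$. The first field is unramified above $\ell$ and the second is totally ramified there. Hence $\widetilde\psi=1$ and $\pi$ is trivial, a contradiction.

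\medskip\noindent
\textbf{Case (ii).} \emph{$\Pi_\fp\cong\St_n$ for every $p\mid N$.} Then $\Pi$ is cuspidal. It is also Steinberg at the conjugate primes, by conjugate self-duality. So $\Pi$ is a form of rank $n$ and level $N$, with $a_{\fq,j}(\Pi)=\theta_i(T_{\fq,j})$ for all $\fq$ and $j$. Since $\theta_i$ takes the value $1$ on all the translations in $\mathcal T$, we have $\dep(\Pi)=m_i$.

\medskip
Two distinct systems with positive $m_i$ agree on the translations. They therefore differ on some $T_{\fq,j}$ and give different forms. Now \eqref{depth} follows from \eqref{sum}.

It remains to show that $(2)$ implies $(1)$ when $\ell$ is admissible. Let $\Pi$ be Eisenstein. By \eqref{eis} and (G3), Theorem \ref{necessary} applies with $k_i=i-1$ and $\alpha_\fp=1$. We take $t=n-1$.

If (a) holds, then $p^{n-i}\equiv1\pmod\ell$ for some $p\mid N$ and some $1\le i\le n-1$. Alternative (b) is excluded by (A1). If (c) holds, then for some $1\le j\le n-1$ one of $A(\omega^{-j}\epsilon^j)$ and $A(\omega^{-j}\epsilon^{j+1})$ is non-zero. The first vanishes by (A2), so $\ell\mid B_{j+1,\epsilon^{j+1}}/(j+1)$ by Lemma \ref{classgroup}. In each case $\ell$ divides a factor of $\mathcal N_n(N)$, and all the factors are $\ell$-integral. \qed

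\medskip
Corollary \ref{primelevel} is the case $N=p$, where the parity condition says that $4\nmid n$.

\section{Proofs of Theorems \ref{necessary} and \ref{discrete}}\label{variants}

\subsection*{Proof of Theorem \ref{necessary}}
Realize $\rho_\Pi$ on a vector space $V$ over a finite extension of $\Q_\ell$, with ring of integers $\OO$ and maximal ideal $\lambda$. Fix $t$. We first find a non-split extension, and then show that it is unramified unless (a) or (b) holds.

Since $\ell\nmid D$, some $\sigma\in\mathrm{Gal}(\overline K/K)$ has $\chi(\sigma)$ a generator of $\F_\ell^\times$. The values $\chi(\sigma)^{k_i}$ are distinct. By Hensel's lemma, $V$ has a basis $e_1,\dots,e_n$ of eigenvectors of $\sigma$ whose eigenvalues reduce to these values. Let $\Lambda$ be the $\OO$-span of the Galois translates of $e_{t+1},\dots,e_n$. As $V$ is irreducible, $\Lambda$ is a stable lattice. Put $\overline\Lambda=\Lambda/\lambda\Lambda$.

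We claim that $\overline\Lambda$ has a non-split subquotient
\begin{equation}\label{ext}
0\to\chi^{k_i}\to W\to\chi^{k_j}\to0,\qquad i\le t<j.
\end{equation}
Suppose not. In any composition series of $\overline\Lambda$, we could then interchange two adjacent factors whenever the lower one has index at most $t$ and the upper one has index greater than $t$. After finitely many interchanges we would obtain a quotient of $\overline\Lambda$ with constituents $\chi^{k_1},\dots,\chi^{k_t}$. Comparing eigenvalues of $\sigma$ shows that $e_{t+1},\dots,e_n$ vanish in this quotient. This is impossible, because their translates generate $\Lambda$.

Now assume that (a) and (b) fail. We examine $W$ at each prime.

\emph{Primes not dividing $\ell ND$.} Here $W$ is unramified by (G1).

\emph{Primes above $\ell$.} Here $W$ splits locally, by (G3) and Lemma \ref{fl}.

\emph{Primes $\fq\mid D$.} Let $q$ be the norm of $\fq$. The restriction of the class of $W$ to inertia is a homomorphism that factors through the tame quotient $\Z_\ell(1)$ and is Frobenius-equivariant. It can be non-zero only if $q\equiv q^{k_i-k_j}\pmod\ell$. Since (b) fails, $W$ is unramified at $\fq$.

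\emph{Primes $\fp\mid N$.} Let $Y\subset\overline\Lambda$ be the reduction of $V_{n-t}\cap\Lambda$, with $V_{n-t}$ as in (G2). The local constituents of $Y$ are unramified, with Frobenius eigenvalues $\alpha_\fp p^m$ for $t\le m\le n-1$. Since (a) fails, none of these is congruent to any of $p^{k_1},\dots,p^{k_t}$. By counting dimensions, the local constituents of $\overline\Lambda/Y$ are $\chi^{k_1},\dots,\chi^{k_t}$, and those of $Y$ are $\chi^{k_{t+1}},\dots,\chi^{k_n}$. The two lists have no local character in common. The subspace of $W$ induced by $Y$ is therefore a line on which the decomposition group acts by $\chi^{k_j}$. This line differs from the subrepresentation $\chi^{k_i}$, so $W$ splits locally.

Thus \eqref{ext} defines a non-zero class in $H^1(K,\F_\ell(k_i-k_j))\otimes\OO/\lambda$ that is unramified everywhere. This gives (c). \qed

\subsection*{Proof of Theorem \ref{discrete}}
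If $e<n$, Corollary \ref{primelevel} provides a form.

Suppose that $e=n$. We change the type at $p$, as in Carayol's lemma \cite{car}. Let $\eta$ be a character of order $\ell$ of the quotient $\F_{p^n}^\times$ of $U_p$, viewed as a character of $U$. Let $\mathcal A(\eta)$ be the module of functions
$$\phi:G(\Q)\backslash G(\A_f)\to\Z_\ell[\zeta_\ell]\quad\text{with}\quad\phi(gu)=\eta(u)\phi(g)\quad(u\in U).$$
The groups $\Gamma_x$ have order prime to $\ell$, so $\eta$ is trivial on each $x^{-1}\Gamma_xx$. Hence $\mathcal A(\eta)$ is free with a basis indexed by $X$. Its reduction modulo $1-\zeta_\ell$ is $\mathcal A/\ell\mathcal A$, compatibly with the operators $T_{\fq,i}$.

By the Deligne-Serre lemma \cite[Lemme 6.11]{dese}, the eigenvalues of the constant function lift to eigenvalues on $\mathcal A(\eta)\otimes\overline\Q_\ell$. Let $\pi$ be a corresponding automorphic representation. Its component $\pi_p$ contains $\eta$, and the conjugates $\eta,\eta^p,\dots,\eta^{p^{n-1}}$ are distinct because $e=n$. So $\pi_p$ is a level zero representation of dimension $n$, and its Jacquet-Langlands transfer is supercuspidal \cite{buhe}. Proposition \ref{bc} now gives an Eisenstein cuspidal representation that is supercuspidal above $p$.

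Finally, suppose that $e>n$ and that $\Pi$ is Eisenstein and square-integrable above $p$. Let $\fp\mid p$. Inertia at $\fp$ acts on the Weil-Deligne representation of $\rho_\Pi$ through a finite group, which is an $\ell$-group by \eqref{eis}. It therefore acts through at most $n$ characters of $\Z_\ell(1)$, and this set of characters is stable under taking $p$-th powers. A non-trivial character has an orbit of length at least $e>n$. So inertia acts trivially, and $\Pi_\fp$ is an unramified twist of $\St_n$.

By (G2) and \eqref{eis}, the sets $\{\alpha_\fp p^m\}$ and $\{p^m\}$, with $0\le m\le n-1$, agree modulo $\lambda$. As $e>n$, each of them has exactly one element $y$ such that $y/p$ is not in the set. Hence $\alpha_\fp\equiv1$. We apply Theorem \ref{necessary} with $k_i=i-1$ and $t=n-1$, as at the end of Section \ref{proofmain}. It gives $\ell\mid\mathcal B_n$ or $e<n$, contrary to our assumptions. \qed

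\section{Numerical examples}\label{examples}
Throughout this section $K=\Q(i)$, so that the split primes are those with $p\equiv1\pmod4$. The statements below are consequences of the theorems, and no Hecke eigenvalues have been computed.

\begin{example}
Let $n=3$, so that $\mathcal B_3=\frac1{12}\cdot\frac12$. Condition (A1) excludes only $3$ and $7$. Condition (A2) holds for all $\ell\ge5$. For $j=1$ this follows from Lemma \ref{classgroup}, since $K_2(\Z[i])=0$ by Tate \cite{tate}. For $j=2$ it is Kurihara's theorem \cite{kur} that $A(\omega^{-2})=0$. Hence $\Sigma(K,3)=\{2,3,7\}$.

So for $\ell\notin\{2,3,7,p\}$, an Eisenstein form of rank $3$ and level $p$ exists if and only if $p\equiv\pm1\pmod\ell$. At level $37$ the only such modulus is $19$. There is no corresponding congruence for classical newforms of weight $2$ and level $37$, by Theorem \ref{mazur}.
\end{example}

\begin{example}
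Let $p=5$ and $\ell=31$, so that $e=3$. No form of rank $3$ and level $5$ is Eisenstein modulo $31$. By Theorem \ref{discrete}, there is nevertheless an Eisenstein representation of rank $3$ that is supercuspidal above $5$. By Theorem \ref{main}, there are Eisenstein forms of level $5$ in ranks $5$, $6$ and $7$.
\end{example}

\begin{example}
We have $B_{7,\epsilon}/7=61/2$. Hence $61$ is a modulus in rank $7$ at every split prime level $p\ne61$. In the same way, Ramanujan's prime $691$ is a modulus in rank $13$ at every split prime level. For $n=7$, $p=37$ and $\ell=19$, the prime $\ell$ divides $p^2-1$, $p^4-1$ and $p^6-1$. By \eqref{depth}, the depths of the Eisenstein forms add up to at least $3$.
\end{example}

\section{Application to the degree of the coefficient field}\label{degree}
Let $K_\Pi$ be the field generated by the numbers $a_{\fq,i}(\Pi)$, and let $d_n(p)$ be the largest degree $[K_\Pi:\Q]$ among forms of rank $n$ and level $p$. Write $P^+(m)$ for the largest prime factor of $m$. The following bound uses the norm argument of Dieulefait-Jim\'enez Urroz-Ribet \cite{djr}, as do the bounds in \cite{bime,kkms}.

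\begin{thm}\label{deg}
Suppose that $4\nmid n$, and let $p$ and $q$ be distinct split primes. If
$$\ell=P^+\Bigl(\prod_{j=1}^{n-1}(p^j-1)\Bigr)>\max\{n+1,D,h,q\},$$
then
$$d_n(p)\ge\frac{\log\ell}{\log(4q^{n-1})}.$$
\end{thm}

\begin{proof}
Let $\Pi$ be an Eisenstein form constructed in Section \ref{proofmain}, and let $\fq\mid q$. Put $\delta=1+q+\dots+q^{n-1}$ and $b=a_{\fq,1}(\Pi)-\delta$. The operator $T_{\fq,1}$ on functions on $X$ is given by a matrix of non-negative integers with row sums $\delta$. So $b$ is an algebraic integer whose conjugates have absolute value at most $2\delta\le4q^{n-1}$. It is non-zero by \eqref{ram}, and $v(b)>0$. Hence $\ell$ divides its norm, and $\ell\le(4q^{n-1})^{[K_\Pi:\Q]}$.
\end{proof}

Let $\rho$ be the Dickman function. For $u>2.678$, the primes with $P^+(p-1)\ge p^{1/u}$ have lower density at least $1-4\rho(u)$; see \cite[Theorem 7.1]{kkms} and the references given there. The split primes have density $1/2$, so we obtain the following.

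\begin{cor}
Suppose that $4\nmid n$, let $q$ be the least split prime, and let $u>2.678$. Then
$$d_n(p)\ge\frac{\log p}{u\log(4q^{n-1})}$$
for a set of split primes $p$ of relative lower density at least $1-8\rho(u)$.
\end{cor}

We end with the two questions that our methods leave open.

\begin{prob}
Is $(1)$ equivalent to $(2)$ in Theorem \ref{main} when {\rm(A2)} fails? In weights other than the trivial one, under what further hypotheses are the conditions of Theorem \ref{necessary} sufficient for a congruence?
\end{prob}

\end{document}
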